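# Directed Bottleneck Paths in Linear Expected Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a comparison-based Las Vegas algorithm that finds a bottleneck $s$–$t$ path, or a bottleneck spanning arborescence, in a directed graph with $m$ edges in $O(m)$ expected time. Whether linear time is possible has been open since the $O(m\log^* n)$ algorithm of Gabow and Tarjan (1988). We also solve deterministic graphical games from a given start vertex in linear expected time, answering a question of Andersson, Hansen, Miltersen and Sørensen. For deterministic algorithms, we replace the iterated logarithm by the inverse Ackermann function in all three problems.

Our method resembles the speculative search that Kaplan, Kozma, Zamir and Zwick used for selection from heaps. Theirs finds an item of given rank; ours finds the first item at which an arbitrary incrementally testable monotone property becomes true.

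## 1. Introduction

Let $G$ be a directed graph with $n$ vertices and $m\ge n-1$ weighted edges. The *bottleneck path* problem asks for an $s$–$t$ path whose largest weight is as small as possible. The *bottleneck arborescence* problem asks the same for a spanning arborescence rooted at $s$.

A *deterministic graphical game* is played by moving a token along the edges of a directed graph with $m$ edges and no isolated vertices. The $k$ vertices without outgoing edges are terminals and carry payoffs. Every other vertex belongs to Min or to Max, and its owner chooses the move there. Infinite play has payoff $0$. To *solve* the game from a nonterminal $s$ is to find the value of $s$ and strategies for both players that are optimal from $s$.

We work in the comparison model. Weights and payoffs can only be compared, and payoffs can also be compared with $0$. All other computation takes place on an ordinary RAM and counts towards the running time.

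### Previous results

The undirected bottleneck problems can be solved in linear time [3]. For directed graphs, the best known bounds were:

- $O(m+n\log n)$ deterministic time, using Fibonacci heaps [10];
- $O(m\log^* n)$ deterministic time, by Gabow and Tarjan [11];
- $O(m\beta(m,n))$ expected time, by Chechik, Kaplan, Thorup, Zamir and Zwick [6], where $\beta(m,n)=\min\{i\ge1:\log^{(i)}n\le m/n\}$.

On sparse graphs the last two bounds are both $O(n\log^* n)$. Chechik et al. also obtained linear time for integer weights on the word RAM, and left linear time in the comparison model open. Punnen [15] extended the Gabow–Tarjan method to general bottleneck problems, with the same $\log^*$ overhead.

For games, Andersson et al. [1] obtained time $O(m(1+\log^*m-\log^*(m/k)))$. Refining an algorithm of Paterson, they also obtained $O(k)$ comparisons in $O(m\log\log k)$ time. They asked whether linear time is possible. A linear-time algorithm was claimed in [6], but Gorbachev [12] gave a counterexample in August 2026. He lists linear time for directed bottleneck paths and for these games as two open questions.

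### New results

Define Ackermann's function by $A(1,j)=2^j$ for $j\ge1$, and by
$$A(c,1)=A(c-1,2),\qquad A(c,j)=A(c-1,A(c,j-1))\qquad(c,j\ge2).$$
For $M\ge k$, let $\alpha(M,k)=\min\{c\ge1:A(c,\lfloor M/k\rfloor)>\log_2k\}$, and write $\alpha(k)=\alpha(k,k)$.

**Theorem 1.** In the comparison model:

1. A bottleneck path, a bottleneck arborescence, and a directed cycle of minimum largest weight can each be found in $O(m)$ expected time. Each can also be found deterministically in $O(m\,\alpha(m))$ time.
2. A deterministic graphical game can be solved from a given vertex in $O(m)$ expected time with $O(k)$ expected comparisons. Deterministically, it can be solved in $O(m\,\alpha(m,k))$ time, or in $O(m\,\alpha(k))$ time with $O(k)$ comparisons.

The randomized algorithms are always correct, and their expected bounds hold for every input.

Thus both open questions have a positive answer when randomization is allowed. We do not obtain deterministic linear time.

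The randomized bounds follow from a general reduction. Let $E$ consist of items $e_1<\dots<e_k$ whose order is unknown; ties between weights are broken by identifier. Write $E_j=\{e_1,\dots,e_j\}$. Let $P$ be a property of subsets of $E$ that is preserved under taking supersets, with $P(\emptyset)$ false and $P(E)$ true. The *critical item* is $e_r$, where
$$r=\min\{j:P(E_j)\text{ holds}\}.$$

A *tester* for $P$ is a deterministic data structure that holds a set $S$, initially empty. It supports inserting an item, after which it reports whether $P(S)$ holds. It makes no weight comparisons, and each insertion takes at least one step. Let $T(j)$ be the largest total number of steps it takes on a sequence of distinct items of $E_j$, in any order. Put $T(j)=T(k)$ for $j>k$.

**Theorem 2.** Suppose an initialized tester is given.

1. If the items are stored in a binary min-heap, the critical item can be found in $O(T(2r))$ expected time. Neither $r$ nor $T$ needs to be known.
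2. If the items are unordered and a bound $\overline T\ge T(k)$ is given, the critical item can be found in $O(\overline T)$ expected time with $O(k)$ expected comparisons.

### The idea

The naive algorithm extracts items from a priority queue in increasing order until $P$ holds, and so sorts them. When $P(S)$ is "$|S|\ge r$", this is the naive algorithm for selection from a heap. Kaplan, Kozma, Zamir and Zwick [13] avoid the sorting by running it on Chazelle's soft heap [5]. They expand corrupted items speculatively, without knowing whether those items are needed, and bound the speculative work by a constant times the necessary work.

Our search is also speculative. One difference is that a speculative step costs $O(1)$ in [13], whereas one speculative edge can set off a search of the whole graph, which may then have to be undone. Bounding the number of speculative items is therefore not enough, and we give each speculation a work budget. With a suitable random budget, the expected wasted work is at most twice the expected useful work, apart from a geometrically decreasing series. Our deterministic algorithm uses a fixed schedule of budgets instead.

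We use the algorithm of [13] directly, to draw batches of items from the heap. (On an unordered array, ordinary selection could do this step.) Median splitting combined with incremental search goes back to [11]. Budgets at geometrically spaced scales are familiar from restart strategies [14]. Chan [4] gave a constant-overhead reduction from optimization to decision under a different hypothesis.

## 2. Speculative search

We use two published results.

* **Selection [2].** A set of $j$ items can be split into its $\lceil j/2\rceil$ smallest and $\lfloor j/2\rfloor$ largest items deterministically in $O(j)$ time.
* **Heap selection [9; 13, Theorem 3.3].** The $j$ smallest items of a binary min-heap can be found, in no particular order, deterministically in $O(j)$ time. We use the algorithm Soft-Select of [13].

A *block* is a set $X=\{e_{a+1},\dots,e_b\}$ of items of consecutive ranks, stored as an unordered list. It is *critical* if it contains $e_r$. The tester is *ready* for $X$ if it holds exactly $E_a$ and $a<r$.

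Suppose the tester is ready for $X$. A *trial* of $X$ with budget $B$ inserts the items of $X$ in list order, recording the old contents of every memory cell that is overwritten. The trial is interrupted, even in the middle of an insertion, if it would exceed $B$ tester steps.

The trial *succeeds* if all the insertions finish and $P$ is still false. In that case the insertions are retained. Otherwise it *fails*, and the record is used to restore the tester's previous state exactly.

Let $w$ be the number of steps that inserting all of $X$ would take from the current state. Then:

> The trial takes $O(1+\min\{B,w\})$ time, including any restoration. It succeeds if and only if $X$ is not critical and $w\le B$.

Both of our algorithms use the following procedure. They differ in the choice of budgets and in how blocks are split.

```text
Visit(X):
    if |X| = 1:
        insert its item, with no budget
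        if P holds, output the item and halt
        return
    optionally run a trial of X; if it succeeds, return
    split X into smaller blocks
    Visit these blocks in increasing order
```

**Lemma 3.** Suppose the tester is ready for $X$. If $X$ is critical, `Visit(X)` outputs $e_r$. Otherwise it returns with exactly the items of $X$ added to the tester and with $P$ false.

*Proof.* Use induction on $|X|$. The singleton case follows from the definition of $r$. A trial can succeed only on a noncritical block, and then it has the stated effect. If the trial fails or is omitted, the tester is ready for the first sub-block. By induction, each noncritical sub-block that is visited leaves the tester ready for the next one, and a critical sub-block outputs $e_r$. ∎

Failed trials are undone exactly. Hence the retained insertions always form one ordinary execution of the tester on a sequence of distinct items.

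## 3. Random budgets: proof of Theorem 2

### The algorithm

Fix an integer parameter $\rho\ge1$. For $i=0,1,2,\dots$, form the block
$$D_i=\{e_j:2^i\le j<2^{i+1},\ j\le k\}$$
and visit it. To form $D_i$, use Soft-Select to find the $\min\{k,2^{i+1}-1\}$ smallest items. If $i>0$, discard those that are at most $\max D_{i-1}$. This takes $O(2^i)$ time.

In `Visit`, every non-singleton block $X$ is tried with budget
$$B=\rho\,|X|\,4^{Z},\qquad \Pr[Z=j]=2^{-j-1}\quad(j=0,1,2,\dots),$$
where $Z$ is drawn independently for each trial. If the trial fails, $X$ is split at its median.

The budget can be drawn lazily. Start with the limit $\rho|X|$. Whenever the limit is reached with work remaining, toss a fair coin. On heads, quadruple the limit; on tails, fail. The cost of the coin tosses is then dominated by the tester steps.

The algorithm is correct by Lemma 3.

### One trial

**Lemma 4.** Let $b,w>0$, and let $B=b4^Z$ with $Z$ as above. Then
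$$\mathbb E\big[B\,\mathbf 1_{B<w}\big]\le 2\,\mathbb E\big[w\,\mathbf 1_{B\ge w}\big]\tag{1}$$
and
$$\mathbb E[\min\{B,w\}]\le3\sqrt{bw}.\tag{2}$$

*Proof.* Let $J$ be the least nonnegative integer with $b4^J\ge w$. Then
$$\mathbb E\big[w\,\mathbf 1_{B\ge w}\big]=w2^{-J},
\qquad
\mathbb E\big[B\,\mathbf 1_{B<w}\big]=\sum_{j<J}b4^j2^{-j-1}=\frac b2(2^J-1).$$
If $J=0$, the second quantity is zero. If $J\ge1$, then $w>b4^{J-1}$, so $2w2^{-J}>b2^J/2$. This proves (1).

It follows that $\mathbb E[\min\{B,w\}]\le3w2^{-J}$. Since $b4^J\ge w$, we have $2^{-J}\le\sqrt{b/w}$, which gives (2). ∎

### All trials

Let $D_p$ be the top-level block containing $e_r$. Then $2^p\le r$, and every item ever inserted has rank less than $2r$. Forming $D_0,\dots,D_p$ takes $O(r)$ time. Put $\tau=T(2r)$, and note that $\tau\ge r$.

**Retained work.** The retained insertions form one execution of the tester on items of rank less than $2r$. They take at most $\tau$ steps in total, whatever the coin tosses are.

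**Failed trials of noncritical blocks.** The visited blocks form a binary forest with fewer than $2r$ leaves, so there are fewer than $2r$ trials. Number them chronologically. If the $i$-th trial exists and its block is noncritical, use its budget $B$ and its full insertion cost $w$ to define
$$W_i=B\,\mathbf 1_{B<w},\qquad U_i=w\,\mathbf 1_{B\ge w}.$$
Otherwise put $W_i=U_i=0$. Thus $W_i$ counts wasted steps and $U_i$ counts retained steps.

Condition on the whole history before the $i$-th trial. This fixes the block, its list order and the tester's state, and hence it fixes $w$. The new variable $Z$ is independent of this history. By (1), $\mathbb E W_i\le2\,\mathbb E U_i$. Summing over $i$ gives
$$\mathbb E\sum_iW_i\le2\,\mathbb E\sum_iU_i\le2\tau.\tag{3}$$

A noncritical block $X$ is split only if its trial fails, and then $W_i=B\ge\rho|X|$. By (3), the expected total size of the noncritical blocks that are split is at most $2\tau/\rho$.

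**Critical blocks.** The critical blocks form a chain starting at $D_p$. The one at depth $j$ has size at most $2^{p-j}\le r2^{-j}$. Their total size is therefore at most $2r$.

Each of them has full insertion cost $w\le\tau$. By (2), the expected total number of tester steps in their trials is at most
$$\sum_{j\ge0}3\sqrt{\rho\,r2^{-j}\,\tau}\le11\sqrt{\rho r\tau}.$$

**Total.** Comparisons are made only when forming and splitting blocks, and a split takes linear time. So the expected running time and the expected number of comparisons are, respectively,
$$O\big(\tau+\sqrt{\rho r\tau}\big)\qquad\text{and}\qquad O(r+\tau/\rho).$$

Taking $\rho=1$ proves part 1 of Theorem 2. For part 2, first build a binary heap in $O(k)$ time, and take $\rho=\lceil\overline T/k\rceil\le2\overline T/k$. Since $r\le k$ and $\tau\le\overline T$, the two bounds become $O(\overline T)$ and $O(k)$. ∎

### Bottleneck paths

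The linear bound for bottleneck paths already follows. Let $P(S)$ say that $t$ is reachable from $s$ using the edges of $S$. The tester keeps adjacency lists of the inserted edges and marks the vertices reachable from $s$.

When $(u,v)$ is inserted with $u$ marked and $v$ unmarked, the tester searches from $v$ through unmarked vertices and marks them. Each inserted edge is examined at most twice, so $T(j)=O(j)$. Theorem 2 finds the critical edge in $O(m)$ expected time, and one more search finds the path.

If the edges are already in a heap and the tester's arrays are initialized, the expected time is only $O(r)$, where $r$ is the rank of the critical edge.

## 4. Threshold networks

The other applications, and the deterministic algorithm, use a common family of testers.

A *threshold network* is a directed multigraph, possibly with cycles. It has $k$ *inputs*, which have no incoming arcs and which are the ordered items $E$. Every other node $v$ is a *gate* with an integer threshold $\theta(v)\ge0$. One gate is the *output*. The size $M$ of the network is its number of nodes plus its number of arcs.

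For $S\subseteq E$, let $\operatorname{cl}(S)$ be the smallest set of nodes that contains $S$ and contains every gate $v$ receiving at least $\theta(v)$ arcs from the set. Let $P(S)$ say that the output lies in $\operatorname{cl}(S)$. This property is monotone.

The tester is the standard counter-based propagation used for Horn formulas [7]. When a node becomes active, it enters a queue. When it leaves the queue, its outgoing arcs are scanned and the counters at their heads are incremented. A gate becomes active when its counter reaches its threshold.

Initialization activates the gates of threshold zero and empties the queue, in $O(M)$ time. An insertion activates an input and empties the queue. Between operations, the active set is $\operatorname{cl}(S)$.

Count removing a node from the queue as one step, and scanning an arc as one step. Each takes $O(1)$ time. Define
$$\phi(S)=\sum_{v\in\operatorname{cl}(S)}(1+\operatorname{outdeg}(v))\le M.$$
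When the tester holds $S$, inserting a set $X$ of new inputs takes exactly
$$\phi(S\cup X)-\phi(S)\tag{4}$$
steps, *regardless of the insertion order*. In particular, $T(k)\le M$. The cases in which $P(\emptyset)$ is true or $P(E)$ is false can be detected in $O(M)$ time without comparisons, and we exclude them.

**Theorem 5.** The critical input of a threshold network can be found:

1. in $O(M)$ expected time with $O(k)$ expected comparisons;
2. deterministically in $O(M\alpha(M,k))$ time;
3. deterministically in $O(M\alpha(k))$ time with $O(k)$ comparisons.

Part 1 is a case of Theorem 2. The next section proves parts 2 and 3. We may assume $k\ge2$.

## 5. Deterministic budgets

With fixed budgets, the same work might be wasted in many nested trials. We control this by occasionally *raising* the budget as the recursion goes deeper. A failure with a raised budget then pays for the cheaper failures above it.

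### 5.1 The schedule

Fix integers $c,g\ge1$. We build a finite sequence $x_g,x_{g+1},\dots$ by calling `Gen(c, 0)` on an empty sequence whose first index is $g$.

```text
Gen(c, l):
    if c = 0, return
    let h be the index of the next term to be appended
    for x = h, h-1, ..., l+1:        (h stays fixed in this loop)
        append x
        Gen(c-1, x)
```

For example, $c=g=2$ gives the sequence $2,3,1,5,4,3,2$.

Say that an index $i\le h$ is *visible from $h$* if $x_i\le x_j$ for all $j$ with $i\le j\le h$.

**Lemma 6.** Every term satisfies $1\le x_h\le h$. At most $c$ indices are visible from any index $h$, and their terms are distinct.

*Proof.* The parameter $l$ is always nonnegative, so all terms are positive. The loop of a call that starts at index $h$ appends values at most $h$, at indices at least $h$. This proves the first claim.

Arrange the indices in an ordered forest. The roots are the indices appended by the outermost loop. The children of an index are those appended by the loop of the recursive call that immediately follows it. The indices are numbered in preorder, and every root-to-leaf path has at most $c$ of them. Terms strictly increase from parent to child. They strictly decrease from left to right among siblings, and among roots.

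Suppose $i<h$ and $i$ is not an ancestor of $h$. Then there are two siblings, or two roots, $i'$ and $h'$ whose subtrees contain $i$ and $h$ respectively. They satisfy $i'\le i<h'\le h$. Hence $x_{h'}<x_{i'}\le x_i$, and $i$ is not visible from $h$.

So all indices visible from $h$ lie on the path from a root to $h$. This path has at most $c$ indices, and their terms are distinct. ∎

**Lemma 7.** The sequence has length $L_c(g)$, where $L_0(j)=L_c(0)=0$ and
$$L_c(j+1)=L_c(j)+1+L_{c-1}\big(L_c(j)+j+1\big)\qquad(c\ge1,\ j\ge0).\tag{5}$$
For all $c,j\ge1$, we have $L_c(j)\ge c$ and $L_{c+1}(j+1)\ge A(c,j)$.

*Proof.* Call $h-l$ the *gap* of a call. We show by induction on $c$ that a call with gap $d$ appends $L_c(d)$ terms, including those of its recursive calls.

Suppose its first $j$ iterations have appended $L_c(j)$ terms. The next iteration appends the value $h-j$ at index $h+L_c(j)$. It then makes a recursive call with gap
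$$(h+L_c(j)+1)-(h-j)=L_c(j)+j+1.$$
By (5), the first $j+1$ iterations append $L_c(j+1)$ terms. The outermost call has gap $g$, so the length is $L_c(g)$.

By (5), $L_c$ is increasing for $c\ge1$, and $L_c(1)=c$. Hence $L_c(j)\ge c$.

We prove the last inequality by induction on $c$, and for fixed $c$ by induction on $j$. We have $L_1(j)=j$, so $L_2(j+1)=2L_2(j)+j+2$. This gives $L_2(j+1)\ge2^j=A(1,j)$. For $c\ge2$,
$$L_{c+1}(2)\ge L_c(3)\ge A(c-1,2)=A(c,1).$$
For $c,j\ge2$,
$$
\begin{aligned}
L_{c+1}(j+1)&\ge L_c\big(L_{c+1}(j)+1\big)\\
&\ge L_c\big(A(c,j-1)+1\big)\\
&\ge A\big(c-1,A(c,j-1)\big)=A(c,j).
\end{aligned}
$$
∎

### 5.2 The algorithm

Given $g$, let $c$ be the least positive integer with $L_c(g)\ge\log_2k$. To find $c$ and the terms we need, run `Gen` for $c=1,2,\dots$, stopping each run after at most $\lceil\log_2k\rceil$ terms. Since $L_c(g)\ge c$, this takes $O(\log^2k)=O(k)$ time.

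Call `Visit(E)`, giving the block $E$ depth $0$, with these rules:

* A block $X$ is split by three rounds of median splitting into at most eight nonempty blocks, each of size at most $\lceil|X|/8\rceil$. These are its children.
* No trial is made at depths less than $g$.
* A non-singleton block at depth $h\ge g$ is tried with budget $B_h=M/4^{x_h}$. That is, it is allowed $\lfloor B_h\rfloor$ steps.

A block at depth $h$ has size at most $\lceil k/8^h\rceil$. If it is not a singleton, then $8^h<k$ and its size is at most $2k/8^h$. In particular, the schedule covers every depth at which a trial occurs. The algorithm is correct by Lemma 3.

### 5.3 Analysis

Assign each input the *mass*
$$\mu(e_j)=\phi(E_j)-\phi(E_{j-1})+M\cdot\mathbf 1_{j=r},$$
and extend $\mu$ additively to sets. Masses are nonnegative, and $\mu(E)\le2M$.

Call a block *failed* if it was tried and its trial failed. Every failed block $X$ at depth $h$ satisfies
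$$\mu(X)\ge B_h.\tag{6}$$
Indeed, if $X$ is critical, then $\mu(X)\ge M\ge B_h$. If it is not, then by (4) its full insertion cost is exactly $\mu(X)$, and this cost exceeded the budget.

**Lemma 8.** The total size of the blocks that are split is $O(gk)$.

*Proof.* Blocks of equal depth are disjoint, so the depths less than $g$ contribute at most $gk$.

At a depth $h\ge g$, only failed blocks are split. By (6) and Lemma 6, there are at most $2M/B_h\le2\cdot4^h$ of them. Each has size at most $2k/8^h$, so together they contribute at most $4k/2^h$. The sum over $h$ is $O(k)$. ∎

**Lemma 9.** The sum $W$ of the budgets of all failed blocks is at most $3cM$.

*Proof.* Every proper ancestor of a visited block was split. So if such an ancestor has depth at least $g$, it is failed.

Call a failed block at depth $i$ *covered* if it has a failed descendant at some depth $h$ with $x_h<x_i$. Call the other failed blocks *uncovered*.

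*Covered blocks.* Let $X$ be covered, at depth $i$. Charge its budget to one such descendant $Y$ of least depth $h$. The blocks strictly between $X$ and $Y$ are failed, so the minimality of $h$ gives $x_j\ge x_i$ for $i\le j<h$. Thus $i$ is visible from $h-1$.

The blocks that charge a fixed $Y$ are ancestors of $Y$, so they have distinct depths. By Lemma 6 their terms $x_i$ are distinct, and all of them exceed $x_h$. The total charge to $Y$ is therefore at most
$$B_h\left(\tfrac14+\tfrac1{16}+\cdots\right)=B_h/3.$$
Summing over all failed $Y$, the covered blocks have total budget at most $W/3$.

*Uncovered blocks.* Fix an input $e$, and consider the uncovered blocks that contain it, if there are any. They are nested. Let the deepest have depth $h$, and let $X$ be any one of them, at depth $i$.

All blocks containing $e$ at depths $i,\dots,h$ are failed. Since $X$ is uncovered, $x_j\ge x_i$ at each of these depths $j$. So $i$ is visible from $h$. By Lemma 6, $e$ lies in at most $c$ uncovered blocks. By (6), the uncovered blocks have total budget at most
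$$\sum_{X\text{ uncovered}}\mu(X)\le c\,\mu(E)\le2cM.$$

Hence $W\le W/3+2cM$, which gives $W\le3cM$. ∎

**Proof of Theorem 5, parts 2 and 3.** Retained insertions take $O(M)$ time, and $O(k)$ blocks are visited. By Lemmas 8 and 9, the algorithm takes $O(gk+cM)$ time and makes $O(gk)$ comparisons.

For part 2, take $g=\lfloor M/k\rfloor+1$. Then $gk\le2M$, and Lemma 7 gives $c\le\alpha(M,k)+1$.

For part 3, take $g=2$. Then Lemma 7 gives $c\le\alpha(k)+1$. ∎

## 6. Applications: proof of Theorem 1

Each problem reduces to a threshold network of size $O(m)$, to which we apply Theorem 5. The graph problems have $m$ inputs, and the games have $k$. Graph instances with no feasible solution are detected in linear time.

### Paths and arborescences

Create one input for each edge. Create one gate for each vertex, with threshold $0$ for $s$ and threshold $1$ for every other vertex. For each edge $e=(u,v)$, add a gate of threshold $2$ that receives arcs from the input $e$ and from $u$, and sends an arc to $v$.

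A vertex lies in $\operatorname{cl}(S)$ exactly when it is reachable from $s$ using edges of $S$. For bottleneck paths, let the output be $t$. For arborescences, let the output be a new gate of threshold $n$ that receives one arc from each vertex.

The edge set $E_r$ contains a feasible solution, and $E_{r-1}$ does not. So the weight of $e_r$ is the optimum. A graph search using the edges of $E_r$ finds an optimal path or arborescence.

### Cycles

We use the decremental greedy approach to bottleneck cycles (see Eppstein [8]). Order the edges by *decreasing* weight, and let an active input stand for a deleted edge.

Give each vertex a gate whose threshold is its in-degree in $G$. For each edge $e=(u,v)$, add a gate of threshold $1$ that receives arcs from the input $e$ and from $u$, and sends an arc to $v$. The output has threshold $n$ and receives one arc from each vertex.

The vertices in $\operatorname{cl}(S)$ are exactly those removed from $G-S$ by repeatedly deleting vertices of in-degree zero. Thus $P(S)$ holds exactly when $G-S$ is acyclic.

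Every cycle of $G$ therefore uses an edge of $E_r$, and so has largest weight at least that of $e_r$. The graph $G-E_{r-1}$ contains a cycle, and all its edges have weight at most that of $e_r$. Any cycle in it is optimal, and one can be found in linear time.

### Games

Reverse all edges of the game. The inputs are the terminals, ordered by increasing payoff, and the output is $s$. Give each Min vertex threshold $1$. Give each Max vertex a threshold equal to its out-degree in the game.

Then $\operatorname{cl}(S)$ is Min's usual attractor of $S$. It has two properties:

* From inside $\operatorname{cl}(S)$, Min forces the play to end in $S$ by always moving to a vertex activated earlier. Every move of Max also leads to a vertex activated earlier.
* From outside $\operatorname{cl}(S)$, Max can keep the token outside. Each Max vertex there has a successor outside, and each Min vertex there has all its successors outside.

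Given $S$, both strategies can be computed in $O(m)$ time.

First test whether $s$ lies in Min's attractor of the terminals with negative payoff. If it does, the critical terminal $e_r$ has some payoff $\lambda<0$. By attracting the token to $E_r$, Min guarantees a payoff of at most $\lambda$. By staying outside $\operatorname{cl}(E_{r-1})$, Max guarantees either a terminal of payoff at least $\lambda$ or infinite play, whose payoff is $0>\lambda$. So the value is $\lambda$, and both strategies are optimal.

If instead $s$ lies in Max's attractor of the terminals with positive payoff, apply the same argument with the players exchanged and the order reversed.

If neither case holds, Max guarantees at least $0$ by avoiding the first attractor, and Min guarantees at most $0$ by avoiding the second. The value is then $0$.

Apart from at most one application of Theorem 5, this takes $O(m)$ time and $O(k)$ comparisons. Since $M\ge m$, we have $\alpha(M,k)\le\alpha(m,k)$. This completes the proof of Theorem 1. ∎

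## 7. Remaining questions

Running the two algorithms in alternation gives $O(m)$ expected time and $O(m\,\alpha(m))$ worst-case time simultaneously. It remains open whether deterministic linear time is possible.

Our method finds one critical value. It does not give a linear-time algorithm for the bottleneck distances from $s$ to all vertices, or for the values of all positions of a game.
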